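\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage[bookmarks]{hyperref}

\def\R{{\mathbb R}}
\def\M{{\mathcal M}}
\def\n{{\mathbf n}}
\def\qand{\quad\mbox{and}\quad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\sgn}{sgn}

\theoremstyle{plain}
\newtheorem*{main}{Main~Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Small Energy Blow Up and the Monopole Equation]{Small Energy Blow Up for Wave Maps with Torsion\\ and Illposedness\\ for the $2+1$ Dimensional Monopole Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The space-time monopole equation, Ward's chiral model and the wave equation of constant mean curvature all belong to the class of wave maps with torsion on $\R^{2+1}$. These are energy critical systems containing the null forms $Q_{\alpha\beta}$. We show that small energy does not imply global regularity in this class. On every target of sufficiently high dimension, an arbitrarily small torsion can cause blow up from smooth data of arbitrarily small energy, even when the usual wave map energy is conserved. The data can be taken small in $H^s\times H^{s-1}$ for any $s<\frac54$, so the exponent in Zhou's local existence theorem cannot be lowered. For the monopole equation itself we prove gauge invariant norm inflation in $H^s$ for $0<s<\frac14$.
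\end{abstract}
\subjclass[2020]{35L71, 35B44, 70S15}
\keywords{monopole, null form, wave maps with torsion, blow up, illposedness}

\maketitle

\section{Introduction}\label{intro}
This paper is about the loss of a quarter of a derivative in the Cauchy problem for the monopole equation on $\R^{2+1}$, and for the wave equations that share its null structure. The monopole equation, due to Ward \cite{Ward89}, relates a connection $A$ and a Higgs field $\phi$ by
\begin{equation}\tag{ME}
F_A=\ast D_A\phi .
\end{equation}
Its scale invariant space is $L^2$. Czubak \cite{Czubak} proved local wellposedness in the Coulomb gauge for small data in $H^s$, $s>\frac14$, and proposed $s>0$ as the goal. Bournaveas and Candy \cite{BC} treated large data in the Lorenz gauge, again for $s>\frac14$. Tesfahun \cite{Tesfahun} came close to scaling, but in Fourier-Lebesgue spaces.

The exponent $\frac14$ comes from the null forms
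\[
Q_{\alpha\beta}(u,v)=\partial_\alpha u\,\partial_\beta v-\partial_\beta u\,\partial_\alpha v .
\]
Wave systems on $\R^{2+1}$ with these nonlinearities are critical in $H^1\times L^2$, and Zhou \cite{Zhou} solved them locally in $H^s\times H^{s-1}$ for $s>\frac54$. Below this exponent the first Picard iterate is unbounded \cite{Zhou,FK}. That rules out iteration in $H^s$, but it does not say what the solutions do. Substitutes have been found in Fourier-Lebesgue spaces \cite{GN} and for the iterates with random data \cite{CCMNS}. The counterexamples of Lindblad \cite{Lindblad} and of Liu and Wang \cite{LW}, which do concern solutions, are for equations without the null condition.

The geometric equations containing $Q_{\alpha\beta}$ are the wave maps with torsion of Anco and Isenberg \cite{AI}. Let $\M$ be a Riemannian manifold with a $3$-form $\Theta$, and write $\Theta(a,b)$ for the vector dual to $\Theta(\cdot,a,b)$. Let $X,Y$ be linearly independent constant vector fields on $\R^{2+1}$. The equation for $u:\R^{2+1}\to\M$ is
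\begin{equation}\tag{TWM}
D^\alpha\partial_\alpha u=\Theta(Xu,Yu),
\end{equation}
where $D$ is the Levi-Civita derivative. It is variational if $\Theta$ is exact. If $X=\partial_t$, the torsion does no work, and the wave map energy
\[
E=\frac12\int_{\R^2}|\partial_tu|^2+|\nabla u|^2
\]
is conserved. Ward's chiral model \cite{Ward88} is of this kind, with $\M=SU(n)$ and $\Theta$ given by the Lie bracket. The wave equation of constant mean curvature, $\square u=2\partial_xu\times\partial_yu$, is another case of (TWM) \cite{CY}. So is (ME) in a light cone gauge (see Section \ref{reduction}).

Without torsion, smooth data of small energy have global smooth solutions. This is a theorem of Tao \cite{Tao01} for spheres, and of Tataru \cite{Tataru} for a class of targets that includes all compact ones. Moreover, by the work of Sterbenz and Tataru \cite{ST}, a singularity must concentrate at least the energy of a harmonic sphere. With torsion, global regularity was proved in \cite{AI} under a translation symmetry. Inverse scattering gives large families of global solutions to Ward's model and to (ME) \cite{DTU,Wu}. Dai, Terng and Uhlenbeck \cite{DTU} ask whether these are owed entirely to integrability, or whether an analytic theory lies behind them.

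We show that there is no small energy theory for (TWM) in general. Let $h$ be an alternating $3$-form on euclidean $\R^m$. We say $\Theta$ \emph{contains $h$ at} $o\in\M$ if $\R^m$ can be identified isometrically with a subspace of $T_o\M$ so that, for some $c\ne0$, the vectors $\Theta_o(a,b)$ and $c\,h(a,b)$ are equal for all $a,b\in\R^m$. Sobolev norms below are taken in normal coordinates at $o$.

\begin{main}
There exist an integer $m$ and an alternating $3$-form $h$ on $\R^m$ with the following property. Suppose $\Theta$ contains $h$ at a point $o\in\M$. Then for any linearly independent $X,Y$, solutions of (TWM) break down in the following sense:
\begin{itemize}
\item \textbf{(Blow Up from Small Data)} For every $s<\frac54$ and $\epsilon>0$ there are $C^\infty$ initial data $(u_0,u_1)$, equal to $(o,0)$ outside a compact set, such that
\[
E+\|(u_0,u_1)\|_{H^s\times H^{s-1}}<\epsilon,
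\]
and there is no smooth solution with these data on $[0,\epsilon]\times\R^2$.
\item \textbf{(Blow Up without Concentration)} There is a smooth solution on a cone $\{-t_0\le t<0,\ x^2+y^2\le t^2\}$, which tends to $o$ at the tip and satisfies
\[
\sup_{x^2+y^2\le t^2}|\partial u(t)|\sim|t|^{-2}\qand\int_{x^2+y^2\le t^2}|\partial u(t)|^2\lesssim|t|^{\frac23}.
\]
\end{itemize}
\end{main}

The symmetry behind the Main Theorem also shows that wellposedness of (ME) does not extend to all $s>0$, whichever gauge is used.

\begin{thm}\label{inflation}
Let $0<s<\frac14$, $\epsilon>0$, and let the gauge group be $SU(n)$, $n\geq2$. There exist a smooth solution $(A,\phi)$ of (ME) on $\R^{2+1}$ and a time $0<t_*<\epsilon$ such that $\partial_xA_x+\partial_yA_y=0$ at $t=0$, and
\[
\|(A_x,A_y,\phi)(0)\|_{H^s}<\epsilon,\qquad\big\|\,|\phi(t_*)|\,\big\|_{H^s}>\epsilon^{-1}.
\]
\end{thm}

\begin{remark}
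The function $|\phi|$ is gauge invariant, and $\|\,|\phi|\,\|_{H^s}\lesssim\|\phi\|_{H^s}$. Hence a solution map that agrees with smooth solutions up to gauge cannot be bounded near zero, or continuous at zero, in $H^s$. The exponent in \cite{Czubak,BC} is therefore sharp up to the endpoint.
\end{remark}

\begin{remark}
The simplest case of the Main Theorem is $\M=\R^m$, $\Theta=h$. It gives the constant coefficient systems $\square u=h(\partial_tu,\partial_yu)$ and $\square u=h(\partial_xu,\partial_yu)$. For them the lifespan is not bounded below on any ball in $H^s\times H^{s-1}$ centered at zero if $s<\frac54$, in contrast with \cite{Zhou}.
\end{remark}

\begin{remark}
Every $\M$ of dimension at least $m$, for example a round sphere, carries an exact $3$-form which contains $h$ at a point and is as small in $C^\infty$ as we like. So Tao's theorem is destroyed by an arbitrarily small variational perturbation that keeps the scaling, the null condition and the conserved energy. Similarly, if $n>m$ we can place a small multiple of $h$ on the diagonal matrices in $\mathfrak{su}(n)$, where the bracket vanishes. Thus the Main Theorem applies to arbitrarily small perturbations of Ward's model and of the form \eqref{lez} of (ME).
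\end{remark}

\begin{remark}
Our $m$ is large and not explicit, and the Jacobi identity is not imposed on $h$. We do not claim blow up for (ME), Ward's model or the constant mean curvature equation themselves. The endpoints $s=\frac54$ in the Main Theorem and $s=0,\frac14$ in Theorem \ref{inflation} are not treated.
\end{remark}

\begin{remark}
Concentration along a light ray goes back to Lindblad \cite{Lindblad}. The plan of first choosing the induced metric of a discretely self-similar solution, then the solution by Nash's theorem \cite{Nash}, and only then the equation, is due to Tao \cite{Tao16}. His problem is energy supercritical, and he has an arbitrary smooth potential at his disposal. Our solutions tend to a point at the singularity, so only the finitely many constants in $\Theta_o$ are available. The main new step is an algebraic construction of these constants (Propositions \ref{nash} and \ref{threeform}).
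\end{remark}

The paper is organized as follows. Section \ref{prelim} contains notation, an algebra of functions adapted to our scaling, and the results we quote. In Section \ref{closer} we relate (ME) to (TWM), describe its scalings, and prove Theorem \ref{inflation}. In Section \ref{selfsim} we construct $h$ together with a self-similar solution of a model equation. Section \ref{mainproof} derives the Main Theorem from this solution.

\section{Preliminaries}\label{prelim}
\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$, and $a\sim b$ if $a\lesssim b\lesssim a$. Greek indices refer to the coordinates $(t,x,y)$ and are raised with the metric $-dt^2+dx^2+dy^2$. The symbol $\nabla$ stands for spatial derivatives, and $\partial$ for all derivatives. Numerical indices always refer to the null coordinates
\[
p_1=t-x,\quad p_2=y,\quad p_3=\tfrac12(t+x).
\]
Thus
\[
\partial_1=\tfrac12(\partial_t-\partial_x),\quad\partial_2=\partial_y,\quad\partial_3=\partial_t+\partial_x,\qquad\square=\partial_2^2-2\partial_1\partial_3 .
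\]
We use the dilations, and the corresponding size function,
\[
\delta_\lambda p=(\lambda p_1,\lambda^2p_2,\lambda^3p_3),\qquad\rho=(p_1^{12}+p_2^6+p_3^4)^{\frac1{12}} .
\]
Each $\delta_\lambda$ is an ordinary dilation composed with a Lorentz boost, and $\rho\circ\delta_\lambda=\lambda\rho$. For a multi-index $\mu$ we set $\langle\mu\rangle=\mu_1+2\mu_2+3\mu_3$.

\subsection{Function Spaces}\label{spaces}
Let $R$ be the real unital algebra of functions on $\R^3\setminus0$ generated by
\begin{equation}\label{gens}
\omega_j=\rho^{-j}p_j,\quad(1+\omega_j^2)^{-1}\quad(j=1,2,3),\qquad\mathsf c=\cos\log\rho,\quad\mathsf s=\sin\log\rho .
\end{equation}
These functions live on the compact quotient $\Sigma$ of $\R^3\setminus0$ by $\delta_{e^{2\pi}}$. They embed $\Sigma$ in $\R^8$ as the real algebraic set defined by
\begin{equation}\label{rels}
\omega_1^{12}+\omega_2^6+\omega_3^4=1,\qquad\mathsf c^2+\mathsf s^2=1,
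\end{equation}
and by the three equations for the reciprocals of $1+\omega_j^2$. In particular $R$ is dense in $C(\Sigma)$. The forms $\vartheta_0=d\log\rho$ and $\vartheta_j=\rho^{-j}dp_j$ satisfy
\begin{equation}\label{forms}
\vartheta_j=d\omega_j+j\omega_j\vartheta_0,\qquad
\vartheta_0=\mathsf c\,d\mathsf s-\mathsf s\,d\mathsf c=\omega_1^{11}\vartheta_1+\tfrac12\omega_2^5\vartheta_2+\tfrac13\omega_3^3\vartheta_3 .
\end{equation}

By Schm\"udgen's theorem, quoted below, a strictly positive element of $R$ is a sum of squares in $R$. So we can complete small positive multiples of $1$ and of the functions \eqref{gens} to a finite family $e=(e_i)$ in $R$ with
\[
\textstyle\sum_ie_i^2=1 .
\]
Let $R_N$ be the span of the products of $N$ members of this family, with repetitions allowed. Since one member is a constant, $R_N$ increases to $R$, and $R_{N+N'}$ is spanned by products of elements of $R_N$ and $R_{N'}$. We say a function in $\rho^kR_N$ has \emph{weight} $k$ and \emph{degree} at most $N$. By \eqref{forms}, $\partial_j$ lowers the weight by $j$ and raises the degree by at most a fixed constant. Also by \eqref{forms}, each $\vartheta_j$ is a combination of the $de_i$ with coefficients in $R$.

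We regard elements of tensor products as functions of two points $(q,p)$ or three points $(q,p,r)$. They have a weight and a degree in each variable. The elements
\[
z_0=\mathsf c(p)\mathsf s(q)-\mathsf s(p)\mathsf c(q),\qquad z_j=\omega_j(q)-\omega_j(p)+j\omega_j(p)z_0
\]
of $R\otimes R$ satisfy, near the diagonal,
\begin{equation}\label{z}
z_j(q,p)=\rho(p)^{-j}(q_j-p_j)+O(|q-p|^2),\quad j=1,2,3 .
\end{equation}

\begin{lem}\label{division}
There are finitely many pairs $\gamma_\nu,\gamma_\nu'\in R\otimes R$, all $O(|q-p|^2)$, such that every $F\in R_a\otimes R_b$ which is $O(|q-p|^4)$ can be written as $\sum F_\nu\gamma_\nu\gamma'_\nu$ with $F_\nu\in R_a\otimes R_b$. The pairs do not depend on $a,b$.
\end{lem}
\begin{proof}
Let $I\subset R\otimes R$ be the ideal of functions vanishing on the diagonal. The map $f\mapsto f(q)-f(p)$ is a derivation from $R$ to $I/I^2$, and the images of the functions \eqref{gens} generate $I/I^2$ over $R$. Applying it to \eqref{rels}, we find that $\mathsf c$ and $\mathsf s$ go to $-\mathsf sz_0$ and $\mathsf cz_0$, and that
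\[
z_0\equiv\omega_1^{11}z_1+\tfrac12\omega_2^5z_2+\tfrac13\omega_3^3z_3\pmod{I^2}.
\]
So $z_1,z_2,z_3$ generate $I/I^2$. Hence an element of $I^k$ equals $\sum_{|\mu|=k}c_\mu(p)z^\mu$ modulo $I^{k+1}$. If it is $O(|q-p|^{k+1})$, then all $c_\mu$ vanish by \eqref{z}. By induction, $F\in I^4$.

Next, the bigraded algebra $\bigoplus_{a,b}R_a\otimes R_b$ is finitely generated. By Hilbert's basis theorem, its ideal $\bigoplus_{a,b}I^4\cap(R_a\otimes R_b)$ has finitely many bihomogeneous generators. Thus $F$ is a combination of finitely many fixed elements of $I^4$ with coefficients in $R_a\otimes R_b$. Each of these fixed elements is a sum of products of two elements of $I^2$.
\end{proof}

\subsection{Results Used}
We need one case of Schm\"udgen's Positivstellensatz.
\begin{theorem*}[\cite{Schmudgen}]
A polynomial which is strictly positive on a compact real algebraic set agrees on that set with a sum of squares of polynomials.
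\end{theorem*}
We also use the classical $H^{k+1}\times H^k$ theory, $k\ge3$, for systems $\square w=F(w,\partial w)$ with smooth $F$ on truncated backward light cones. It consists of energy estimates between spacelike planes, uniqueness and persistence of higher regularity. It also says that the set of data and parameters for which the solution exists on a given truncated cone is open, and that the solution depends smoothly on them.

\section{A Closer Look at the Monopole Equation}\label{closer}
\subsection{Reduction to a Wave Equation}\label{reduction}
In components (ME) reads
\[
D_t\phi=F_{xy},\quad D_x\phi=F_{ty},\quad D_y\phi=F_{xt},
\]
where $D_\alpha\phi=\partial_\alpha\phi+[A_\alpha,\phi]$ and $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha+[A_\alpha,A_\beta]$. Following Leznov \cite{Leznov}, we take a Lie algebra valued function $K$ and set
\begin{equation}\label{potential}
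A_t=-A_x=\partial_2K,\qquad A_y=\phi=\partial_3K .
\end{equation}
The third equation then holds identically, and each of the first two becomes
\begin{equation}\label{lez}
\square K=2[\partial_2K,\partial_3K].
\end{equation}
With an invariant inner product the bracket is a $3$-form. So \eqref{lez} is a case of the model equation
\begin{equation}\label{model}
\square K=h(\partial_2K,\partial_3K),\qquad K:\R^{2+1}\to\R^m,
\end{equation}
which is (TWM) with a flat target and a constant $3$-form $h$. This equation has two independent scalings. If $K$ is a solution, so is
\begin{equation}\label{scalings}
\theta K(\kappa p_1,\kappa\theta^{-1}p_2,\kappa\theta^{-2}p_3),\qquad\kappa,\theta>0 .
\end{equation}
The choice $\kappa=\theta^{-1}=\lambda$ gives $\lambda^{-1}K\circ\delta_\lambda$.

\subsection{An Explicit Solution}
Identify $\mathfrak{su}(2)\subset\mathfrak{su}(n)$ with $\R^3$ and the cross product. The next solution is a way of writing one of Ward's double pole solitons \cite{Ward95}. We check it directly.

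\begin{lem}\label{explicit}
Let $S=1+x^2+y^2$, $\n=S^{-1}(2x,2y,2-S)$ and $\nu=\n-t\n_x$. Then $K=2\nu/|\nu|^2$ is a smooth solution of \eqref{lez} on $\R^{2+1}$. The derivative $\partial_3K$ vanishes exactly where $t=0$, and with $\ell=(S+|t|)^{1/2}$,
\begin{equation}\label{decay}
|\partial^jK|\lesssim\ell^{-j-1}\left(1+|t|/\ell\right),\quad j=1,2 .
\end{equation}
\end{lem}
\begin{proof}
Let $\mu=2/S$, $a=\n_x$, $b=\n_y$, $\xi=\mu x$ and $\zeta=\mu y$. Then $a/\mu,b/\mu,\n$ is a positive orthonormal frame, and
\[
a_x=-\mu^2\n-\xi a+\zeta b,\qquad a_y=-\zeta a-\xi b,\qquad\triangle\n=-2\mu^2\n .
\]
We have $|\nu|^2=1+t^2\mu^2$ and $\partial_3\nu=-ta_x$. Also $dK=2|\nu|^{-2}\mathcal R\,d\nu$, where $\mathcal R$ is the reflection in $\nu^\perp$. This gives the claim about $\partial_3K$, and turns \eqref{lez} into
\begin{equation}\label{nueq}
|\nu|^2\square\nu-4(\nu\cdot\partial^\alpha\nu)\partial_\alpha\nu+2(\partial^\alpha\nu\cdot\partial_\alpha\nu)\nu=4t\,(b-ta_y)\times a_x .
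\end{equation}
With $Z=\xi^2+\zeta^2$ we compute
\begin{align*}
\square\nu&=-\mu^2(2\nu+4t\xi\n),\\
(\nu\cdot\partial^\alpha\nu)\partial_\alpha\nu&=\mu^2\big(ta-t^2(\xi a+\zeta b)-t^3(\mu^2\xi\n+Za)\big),\\
\partial^\alpha\nu\cdot\partial_\alpha\nu&=\mu^2\big(|\nu|^2+4t\xi+2t^2Z\big).
\end{align*}
Both sides of \eqref{nueq} are now seen to equal $4\mu^2\big(t(\xi\n-a)+t^2(Z\n-\xi a+\zeta b)\big)$.

For \eqref{decay} note that $|\nu|\sim\ell^2/S$, and $|\partial^j\nu|\lesssim S^{-\frac{j+1}2}+|t|S^{-\frac{j+2}2}$ for $j=1,2$. Therefore
\[
|\partial K|\lesssim(S+|t|S^{\frac12})\ell^{-4},\qquad|\partial^2K|\lesssim(S^{\frac12}+|t|)\ell^{-4}+(S+t^2)\ell^{-6},
\]
and we use $S,|t|\le\ell^2$.
\end{proof}

\subsection{Proof of Theorem \ref{inflation}}
The solution above shrinks from size $T^{1/2}$ at time $-T$ to size $1$ at time $0$. We use \eqref{scalings} to make this happen quickly and from small data. Given a large $T$, let $\theta$ be small depending on $T$, and set
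\[
\kappa=T^{\frac14}\theta^{2-\frac1{2s}},\qquad\mbox{so that}\qquad\theta^{\frac12-2s}\kappa^s=T^{\frac s4}.
\]
Since $s<\frac14$, we have $\kappa\to\infty$ as $\theta\to0$. Define $(A,\phi)$ by \eqref{potential} from the solution
\[
\theta K(q),\qquad q=(\kappa p_1-T,\ \kappa\theta^{-1}p_2,\ \kappa\theta^{-2}p_3).
\]
The slice at time $t$ is mapped to the plane $q_1+2\theta^2q_3=2\kappa t-T$. On it
\[
q_2=\kappa\theta^{-1}y,\qquad q_3=\tfrac12\kappa\theta^{-2}(t+x),\qquad dx\,dy=2\theta^3\kappa^{-2}dq_2\,dq_3 .
\]
Furthermore,
\begin{equation}\label{pointwise}
|(A,\phi)|\lesssim\kappa\theta^{-1}|\partial K(q)|,\qquad|\nabla(A,\phi)|\lesssim\kappa^2\theta^{-3}|\partial^2K(q)| .
\end{equation}
All implicit constants are independent of $T$ and $\theta$.

\smallskip\noindent\textit{\textbf{(Initial Time)}}
Let $(t',x',y')$ be the cartesian coordinates of $q$. The plane corresponding to $t=0$ is $(1+\theta^2)t'=(1-\theta^2)x'-T$. There $|t'|\le T+|x'|$ and $\ell^2\gtrsim T+x'^2+y'^2$, so \eqref{decay} gives
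\begin{equation}\label{onplane}
|\partial^jK(q)|\lesssim T^{\frac12}(T+x'^2+y'^2)^{-\frac{j+1}2},\qquad x'=(1+\theta^2)q_3+\tfrac T2,\quad y'=q_2 .
\end{equation}
By \eqref{pointwise}, the data are $O(\theta^{1/2})$ in $L^2$ and $O(\kappa\theta^{-3/2}T^{-1/2})$ in $\dot H^1$. Interpolating,
\begin{equation}\label{smalldata}
\|(A,\phi)(0)\|_{H^s}\lesssim\theta^{\frac12}+\theta^{\frac12-2s}\kappa^sT^{-\frac s2}=\theta^{\frac12}+T^{-\frac s4}.
\end{equation}

\smallskip\noindent\textit{\textbf{(Final Time)}}
At $t_*=T/(2\kappa)$ we have $|\phi|=\kappa\theta^{-1}G_\theta(q_2,q_3)$, where $G_\theta=|\partial_3K|(-2\theta^2q_3,q_2,q_3)$. As $\theta\to0$, $G_\theta$ converges locally uniformly to $G_0$, which vanishes exactly where $q_3=0$. So $G_\theta(q_2,q_3+1)-G_\theta(q_2,q_3)$ has $L^2$ norm bounded below. A unit shift in $q_3$ is a shift in $x$ by $d=2\theta^2/\kappa$. Since $\|f(x+d,y)-f(x,y)\|_{L^2}\lesssim d^s\|f\|_{H^s}$, we obtain
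\begin{equation}\label{large}
\big\|\,|\phi(t_*)|\,\big\|_{H^s}\gtrsim d^{-s}\theta^{\frac12}\sim T^{\frac s4}.
\end{equation}

\smallskip\noindent\textit{\textbf{(Coulomb Condition)}}
We argue as Uhlenbeck \cite{Uhlenbeck}, on the sphere $S^2=\R^2\cup\{\infty\}$. For $r=(x^2+y^2)^{1/2}\ge1$ and $t=0$, \eqref{pointwise} and \eqref{onplane} give
\[
r^2|(A,\phi)|+r^3|\nabla(A,\phi)|\lesssim T^{\frac12}\kappa^{-1}.
\]
Hence the one-forms $a=A_xdx+A_ydy$ and $\phi\,dy$ are $O(T^{1/2}\kappa^{-1})$ in $W^{1,3/2}\subset H^s$ near the point $\infty$. With \eqref{smalldata}, they are small in $H^s(S^2)$. Consider
\[
(a,\chi)\mapsto d^\ast(e^\chi ae^{-\chi}+e^\chi de^{-\chi}),
\]
where $\chi\in H^{s+1}(S^2)$ has mean zero. This is a smooth map into the mean zero elements of $H^{s-1}(S^2)$, and its derivative in $\chi$ at $(0,0)$ is the Laplacian. The implicit function theorem gives a zero with $\|\chi\|_{H^{s+1}}\lesssim\|a\|_{H^s}$. Since $\chi\in W^{1,p}$ for some $p>2$, it is smooth on $\R^2$ by elliptic regularity.

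The Coulomb condition is conformally invariant. Pulling back one-forms from $S^2$ to $\R^2$ is bounded on $L^2$ and on $H^1$, hence on $H^s$. So the time independent gauge transformation $e^\chi$ produces Coulomb data of size $O(\theta^{1/2}+T^{-s/4}+T^{1/2}\kappa^{-1})$ in $H^s$, and it does not affect \eqref{large}. We finish by taking first $T$ large and then $\theta$ small.\qed

\section{A Self-Similar Solution of the Model Equation}\label{selfsim}
In this section we prove the following.

\begin{thm}\label{profile}
There exist $m$, an alternating $3$-form $h$ on $\R^m$, and a smooth solution $K:\R^3\setminus0\to\R^m$ of \eqref{model}, such that $\partial_3K$ vanishes nowhere and
\[
K\circ\delta_\lambda=\lambda K\qquad\mbox{for }\lambda=e^{-2\pi}.
\]
\end{thm}

We look for $K$ with components in $\rho R$, which makes the self-similarity automatic. For any map $K$, the induced metric $g_{jk}=\partial_jK\cdot\partial_kK$ satisfies
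\begin{equation}\label{stress}
\begin{split}
K\cdot\square K&=\tfrac12\square|K|^2-g_{22}+2g_{13},\\
\partial_1K\cdot\square K&=\partial_2g_{12}-\tfrac12\partial_1g_{22}-\partial_3g_{11},\\
\partial_2K\cdot\square K&=\partial_2(\tfrac12g_{22}+g_{13})-\partial_1g_{23}-\partial_3g_{12},\\
\partial_3K\cdot\square K&=\partial_2g_{23}-\tfrac12\partial_3g_{22}-\partial_1g_{33}.
\end{split}
\end{equation}
For a solution of \eqref{model} the last two lines vanish. We impose one more condition, which is used in \eqref{compat} below. Call $g=\sum g_{jk}dp_jdp_k$ \emph{admissible} if it is positive definite, $g_{jk}\in\rho^{2-j-k}R$, the right hand sides of the last two lines of \eqref{stress} vanish, and
\begin{equation}\label{extra}
g_{22}+4g_{13}=0 .
\end{equation}
We find first an admissible $g$, then $K$, and finally $h$.

\subsection{The Metric}
\begin{prop}\label{metric}
An admissible metric exists.
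\end{prop}
\begin{proof}
Set
\[
g_{33}=\psi_0,\quad g_{23}=-\psi_1,\quad g_{22}=4\psi_2,\quad g_{13}=-\psi_2,\quad g_{12}=-2\psi_3 .
\]
We need $\psi_j\in\rho^{j-4}R$ such that
\begin{equation}\label{psi}
\begin{pmatrix}\partial_1&\partial_2&2\partial_3&0\\0&\partial_1&\partial_2&2\partial_3\end{pmatrix}\psi=0
\qand
\begin{pmatrix}\psi_0&\psi_1\\\psi_1&4\psi_2\end{pmatrix}>0 .
\end{equation}
Then, since $\Sigma$ is compact, a large constant $g_{11}$ makes $g$ positive definite.

\smallskip\noindent\textit{\textbf{(A Solution without Homogeneity)}}
Let $L=1+p_1^2$ and
\[
\sigma=L^{-\frac12}p_1,\qquad\beta=L^{-1}p_2,\qquad\alpha=L^{-\frac32}\left(p_3-\tfrac83\beta^2p_1^3-\tfrac43p_1^3-4p_1\right).
\]
The vector field $\partial_1+V_2\partial_2+V_3\partial_3$ with
\[
V_2=2\beta\sigma L^{\frac12},\qquad V_3=(3\alpha\sigma+8\beta^2\sigma^2+4)L
\]
annihilates $\alpha$ and $\beta$. Take a smooth even $\zeta\ge0$, supported in $[-1,1]$, with $\zeta(0)>0$ and integral one. Define
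\[
\chi_0=L^{-\frac52}e^{-\beta^2/2}\zeta(\alpha),\qquad\chi_1=V_2\chi_0,\qquad\chi_2=\tfrac12V_3\chi_0 .
\]
For fixed $p_1$ we have $d\alpha\,d\beta=L^{-5/2}dp_2dp_3$. So $\chi$ solves the first equation in \eqref{psi}, which is the continuity equation for this vector field. The matrix in \eqref{psi} is positive definite where $\chi_0>0$, because $2V_3>V_2^2$ for $|\alpha|\le1$, and it is zero elsewhere. Next,
\[
\int\chi_1dp_3=\frac{2\beta p_1}Le^{-\beta^2/2},\qquad\int\chi_2dp_3=\Big(2+\frac{4\beta^2p_1^2}L\Big)e^{-\beta^2/2}.
\]
Both $\partial_1$ of the first integral and $-\partial_2$ of the second are equal to
\[
L^{-1}(2\beta-8\beta\sigma^2+4\beta^3\sigma^2)e^{-\beta^2/2}.
\]
Therefore
\[
\chi_3=-\frac12\int_{-\infty}^{p_3}(\partial_1\chi_1+\partial_2\chi_2)
\]
is also supported in $|\alpha|\le1$, and the second equation holds.

Let $\mathcal S^k$ consist of the functions $L^{k/2}e^{-\beta^2/2}P$, where $P$ is a polynomial in $\sigma,\beta$ whose coefficients are smooth functions of $\alpha$ supported in $[-1,1]$. The operator $L^{j/2}\partial_j$ takes each of $\log L,\sigma,\beta,\alpha$ to a polynomial in $\sigma,\beta,\alpha$. Hence $\partial_j\mathcal S^k\subset\mathcal S^{k-j}$, and $\chi_j\in\mathcal S^{j-5}$ for $0\le j\le3$. Since $1+\rho\lesssim L^{1/2}(1+|\beta|)$ for $|\alpha|\le1$, it follows that
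\begin{equation}\label{symbol}
|\partial^\mu\chi_j|\lesssim(1+\rho)^{j-5-\langle\mu\rangle}.
\end{equation}

\smallskip\noindent\textit{\textbf{(A Homogeneous Solution)}}
The functions $\lambda^{4-j}\chi_j\circ\delta_\lambda$ solve the same two equations. By \eqref{symbol}, the integrals
\[
\bar\psi_j(p)=\int_0^\infty\lambda^{4-j}\chi_j(\delta_\lambda p)\frac{d\lambda}\lambda
\]
converge with all derivatives, locally uniformly for $p\neq0$. They satisfy $\bar\psi_j\circ\delta_\lambda=\lambda^{j-4}\bar\psi_j$ for all $\lambda>0$. They also satisfy both parts of \eqref{psi}, because $\chi_0(\delta_\lambda p)>0$ for small $\lambda$.

\smallskip\noindent\textit{\textbf{(An Algebraic Solution)}}
Approximate $\bar\psi_j$ in $C^2(\{\rho=1\})$ by a polynomial in $\omega$, and extend it homogeneously to $\tilde\psi_j\in\rho^{j-4}R$. The errors $f_0,f_1$ in the two equations lie in $\rho^{-5}R$ and $\rho^{-4}R$. They are homogeneous under all $\delta_\lambda$, and small in $C^1(\{\rho=1\})$. If $f$ is homogeneous of weight $k>-6$, then $(k+6)f=\sum_i\partial_i(ip_if)$. Using this twice,
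\[
f=\sum_{i,l}\partial_i\partial_l\,\frac{il\,p_ip_lf}{(k+6)(k+i+6)} .
\]
The $2\times2$ minors of the operator in \eqref{psi} span all the $\partial_i\partial_l$. So by Cramer's rule, $(f_0,f_1)$ is the image under this operator of a vector whose entries are fixed linear combinations of first derivatives of $p_ip_lf_0$ and $p_ip_lf_1$. Keeping the terms of the matching weight, we may take its $j$th entry in $\rho^{j-4}R$. Subtract this vector from $\tilde\psi$. The equations now hold exactly, and positivity persists if the approximation was close enough.
\end{proof}

\subsection{The Map}
We need a version of Nash's theorem in which the components of the map fill out an entire space $\rho R_N$.

\begin{prop}\label{nash}
Let $g$ be admissible. For every sufficiently large $N$ there is a map $K$ which induces $g$, and whose components form a basis of $\rho R_N$.
\end{prop}
\begin{proof}
Let $\varphi_0=\log\rho$ and $\varphi_j=2\arctan\omega_j$. By a \emph{phase} we mean an integer combination $\varphi$ of these four functions. Then $\cos\varphi,\sin\varphi\in R$, and
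\begin{equation}\label{phases}
\vartheta_j=\tfrac12(1+\omega_j^2)d\varphi_j+j\omega_jd\varphi_0 .
\end{equation}
Hence at each point the real multiples of differentials of phases are dense in the cotangent space. Let $\Phi$ be the finite set of the phases $\varphi_j$ and $\varphi_j+\varphi_k$, $0\le j,k\le3$. Let $g_0=\vartheta_0^2+\sum de_i^2$, and fix $\epsilon>0$ so that
\[
g'=\rho^{-2}g-2\epsilon g_0-\epsilon\sum_{\varphi\in\Phi}d\varphi^2
\]
is positive definite on $\Sigma$.

By a partition of unity and the density of $R$, we can approximate $g'$ uniformly by finite sums $\sum a^2d\varphi^2$, where $a\in R$ and $\varphi$ are phases. The error has coefficients in $R$ with respect to $\vartheta_1,\vartheta_2,\vartheta_3$. By \eqref{phases} and polarization it equals $\sum_{\Phi}c_\varphi d\varphi^2$, with $c_\varphi\in R$ and $|c_\varphi|<\epsilon$ if the approximation is close enough. Each $\epsilon+c_\varphi$ is a sum of squares in $R$. We obtain an exact identity
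\begin{equation}\label{decomp}
g=2\epsilon\rho^2g_0+\sum_\nu(\rho a_\nu)^2(d\varphi^\nu)^2,
\end{equation}
with finitely many $a_\nu\in R$ and phases $\varphi^\nu$.

Since $|e|=1$, the map
\[
V_N=N^{-\frac12}\rho\,\big(e^{\otimes N},\sqrt{N-1}\big)
\]
induces $\rho^2g_0$ for every $N\geq1$. Its components span $\rho R_N$. Fix $N_0$ and a constant matrix $P$ with $(\rho a_\nu)_\nu=PV_{N_0}$. Then fix an integer $k$ so large that $\epsilon-k^{-2}P^TP$ is positive definite. Nash's spiral $k^{-1}\rho a_\nu(\cos k\varphi^\nu,\sin k\varphi^\nu)$ induces
\[
(\rho a_\nu)^2(d\varphi^\nu)^2+k^{-2}\big(d(\rho a_\nu)\big)^2 .
\]
Let $K$ be the direct sum of these spirals, of $(\epsilon-k^{-2}P^TP)^{1/2}V_{N_0}$, and of $\epsilon^{1/2}V_N$. The terms with $k^{-2}$ cancel, so $K$ induces $g$ by \eqref{decomp}. For large $N$ its components span exactly $\rho R_N$. Finally, replace the target by the linear span of the image of $K$, with an orthonormal basis. This makes the components linearly independent.
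\end{proof}

\subsection{The Three-Form}
Theorem \ref{profile} follows from the two propositions above and the next one, since $|\partial_3K|^2=g_{33}>0$.

\begin{prop}\label{threeform}
If $N$ is large enough, then every map $K$ whose components form a basis of $\rho R_N$, and whose induced metric is admissible, solves \eqref{model} for some alternating $3$-form $h$.
\end{prop}
\begin{proof}
Throughout, $W(q,p,r)$ denotes a totally antisymmetric function of weight $1$ in each variable. For a pair $\alpha=(\alpha_2,\alpha_3)$ of functions of $(q,p)$ let $\curl\alpha=\partial_{p_2}\alpha_3-\partial_{p_3}\alpha_2$. Define
\[
\alpha_j[W]=\partial_{r_j}W\big|_{r=p},\qquad\mathcal QW=\curl\alpha[W]=2\partial_{p_2}\partial_{r_3}W\big|_{r=p}.
\]
All pairs $\alpha$ below have, like $\alpha[W]$, components $\alpha_j$ of weight $1$ in $q$ and $2-j$ in $p$. It is enough to find $W$, of degree at most $N$ in each variable, such that
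\begin{equation}\label{goal}
\mathcal QW=B_0,\qquad\mbox{where}\quad B_0(q,p)=K(q)\cdot\square K(p).
\end{equation}
Indeed, then $W=\frac12\sum h_{IJL}K_I(q)K_J(p)K_L(r)$ with $h$ alternating, and \eqref{goal} says that
\[
K(q)\cdot\big(\square K-h(\partial_2K,\partial_3K)\big)(p)=0 .
\]
The $K_I$ are linearly independent, so \eqref{model} follows.

The difficulty is to keep the degree at most $N$, although every operation raises it. We gain room from the fact that $\mathcal Q$ merges two variables. Below, $C$ is independent of $N$ and $K$, and is increased a fixed number of times. Call a function \emph{tame} if its degrees are at most
\[
\begin{array}{ll}
\frac34N+C\mbox{ in each variable,}&\mbox{for a function of }(q,p,r),\\[2pt]
\frac34N+C\mbox{ in }q\mbox{ and }\frac32N+C\mbox{ in }p,&\mbox{for a function of }(q,p),\\[2pt]
\frac94N+C,&\mbox{for a function of }p .
\end{array}
\]
Tameness is preserved by differentiation, by multiplication by fixed functions, by permutations of $(q,p,r)$, and by the successive restrictions $r=p$ and $q=p$. Conversely, by splitting products of the $e_i$, we can extend a tame function of weight zero from either diagonal to a tame function of one more variable.

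It follows that we can \emph{prescribe leading terms} along the diagonal. Let $c$ be tame of weight $k+l-\langle\mu\rangle$, and let $\tilde c(q,p)$ be a tame extension of $\rho^{\langle\mu\rangle-k-l}c$. By \eqref{z},
\[
\rho(q)^k\rho(p)^l\,\tilde c\,z^\mu=c(p)(q-p)^\mu+O(|q-p|^{|\mu|+1}).
\]
The same works for three variables and monomials in $q-p$ and $r-p$. If the prescribed homogeneous polynomial, with its coefficients frozen, is antisymmetric in $q,p,r$, then antisymmetrizing does not change the leading term. We use this only for polynomials of degree at most four.

\smallskip\noindent\textit{\textbf{Step 1. Reduction to a tame problem.}}
Let $f\in\rho R_N$ be a component of $K$. Then $\square f=\curl(2\partial_1f,\partial_2f)$, and
\[
2\partial_1f\,dp_2+\partial_2f\,dp_3=\rho^2\sum c_i\,de_i,\qquad c_i\in R_{N+C}.
\]
Write $c_i$ as a sum of products $ab$, with both factors of degree at most $\frac12N+C$. Observe that
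\[
\rho^2ab\,de_i=\rho a\,d(\rho be_i)-\rho ae_i\,d(\rho b).
\]
Hence $\square f$ is a sum of terms $\{v,v'\}=\partial_2v\,\partial_3v'-\partial_3v\,\partial_2v'$, where $v,v'$ have weight $1$ and degree at most $\frac12N+C$. Let $W$ be one half of the determinant of the values of $f,v,v'$ at $q,p,r$. Then
\[
\mathcal QW=f(q)\{v,v'\}(p)+v(q)\{v',f\}(p)-v'(q)\{v,f\}(p).
\]
The last two terms together are the curl of $\big(v(q)v'(p)-v'(q)v(p)\big)\partial_jf(p)$, which is tame. Summing over all terms and all components, we get $W_1$ such that
\[
B_1=B_0-\mathcal QW_1
\]
is the curl of a tame pair. For large $N$, $W_1$ has degree at most $N$ in each variable. Moreover it is a sum of products of total degree at most $2N+C$.

\smallskip\noindent\textit{\textbf{Step 2. Terms of order zero and one.}}
Define functions of $p$ by
\[
\ell_0B=B\big|_{q=p},\qquad\ell_jB=\partial_{q_j}B\big|_{q=p},\qquad\tau_{jk}W=2\partial_{p_j}\partial_{r_k}W\big|_{q=r=p}.
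\]
Antisymmetry of $W$ gives, for $B=\mathcal QW$,
\begin{equation}\label{identities}
\ell_0B=\tau_{23}W,\qquad\ell_2B=\ell_3B=0,\qquad3\ell_1B-\partial_1\ell_0B=\partial_2\tau_{31}W+\partial_3\tau_{12}W .
\end{equation}
For the last identity, expand $\partial_1\tau_{23}W+\partial_2\tau_{31}W+\partial_3\tau_{12}W$ by the chain rule. The terms with two derivatives in the same variable cancel in pairs, and each of the other three equals $\ell_1B$.

The functions $\ell_0B_0,\dots,\ell_3B_0$ are the four lines of \eqref{stress}. By admissibility $\ell_2B_0=\ell_3B_0=0$, and
\begin{equation}\label{compat}
3\ell_1B_0-\partial_1\ell_0B_0=\partial_2\big(3g_{12}-\tfrac12\partial_1\partial_2|K|^2\big)+\partial_3\big(\partial_1^2|K|^2-3g_{11}\big).
\end{equation}
Here \eqref{extra} has removed the term $-\frac12\partial_1(g_{22}+4g_{13})$. Combining this with \eqref{identities} for $W_1$, we get
\[
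\ell_2B_1=\ell_3B_1=0,\qquad3\ell_1B_1-\partial_1\ell_0B_1=\partial_2t_{31}+\partial_3t_{12}.
\]
The functions $t_{31}$ and $t_{12}$ have degree at most $2N+C$, so they are tame. Set $t_{23}=\ell_0B_1$ and $t_{kj}=-t_{jk}$. Each $t_{jk}$ has weight $3-j-k$. The polynomial
\[
\frac12\sum_{j,k}t_{jk}(p-q)_j(r-q)_k
\]
is antisymmetric in $q,p,r$, so it is the leading term of a tame $W_2$. Then $\tau_{jk}W_2=t_{jk}$. By \eqref{identities}, $\ell_0,\dots,\ell_3$ all annihilate $B_2=B_1-\mathcal QW_2$. In other words $B_2=O(|w|^2)$, where $w=q-p$.

\smallskip\noindent\textit{\textbf{Step 3. Terms of order two.}}
Let $P$ be a quadratic form, and suppose $W$ has the antisymmetric leading term
\[
\big(P(q-p)+P(p-r)+P(r-q)\big)\big((p-q)_2(r-q)_3-(p-q)_3(r-q)_2\big).
\]
Then $\alpha[W]$ has leading term $2P(w)(w_3,-w_2)$. On leading terms $\partial_p$ acts as $-\partial_w$, so $\mathcal QW$ has leading term
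\[
2\,(2+w_2\partial_{w_2}+w_3\partial_{w_3})P(w).
\]
This operator multiplies each monomial by a positive number. So there is a tame $W_3$ with $B_3=B_2-\mathcal QW_3=O(|w|^3)$. We still have $B_3=\curl\alpha$ for a tame pair $\alpha$.

\smallskip\noindent\textit{\textbf{Step 4. Improving $\alpha$.}}
Suppose $\alpha=O(|w|^k)$ with $0\le k\le3$. Since $\curl\alpha=O(|w|^3)$, the part of $\alpha$ of order $k$ has zero curl in $(w_2,w_3)$. It is therefore equal to $-(\partial_{w_2}P,\partial_{w_3}P)$ for a homogeneous polynomial $P$ of degree $k+1$, whose coefficients are constant multiples of Taylor coefficients of $\alpha$. Take a tame $\beta(q,p)$, of weight $1$ in $q$ and $2$ in $p$, with leading term $P$. Subtracting $(\partial_{p_2}\beta,\partial_{p_3}\beta)$ from $\alpha$ keeps its curl and makes it $O(|w|^{k+1})$. After four such steps, $\alpha=O(|w|^4)$.

\smallskip\noindent\textit{\textbf{Step 5. The remainder.}}
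Express $dp_2,dp_3$ through the $de_i$ and apply Lemma \ref{division}. The form $\alpha_2dp_2+\alpha_3dp_3$ becomes a sum of terms
\[
\rho(q)\rho(p)^2F(q,p)\,\gamma(q,p)\gamma'(q,p)\,de_i(p),
\]
where $F$ is tame and $\gamma,\gamma'$ is one of the fixed pairs. Let $\tilde F(q,p,r)$ be a tame extension of $F$. Let $U$ be the sum of the corresponding functions
\[
\rho(q)\rho(p)\rho(r)\tilde F(q,p,r)\,\gamma(q,p)\gamma'(q,r)\big(e_i(r)-e_i(p)\big),
\]
and set $W_4=\frac12\sum_\pi\sgn(\pi)\,U\circ\pi$, where $\pi$ runs over the permutations of $q,p,r$. The function $U$ vanishes to second order where $q=p$ and where $q=r$. So only the identity and the transposition of $p$ and $r$ contribute to $\alpha[W_4]$, and each contributes $\frac12\alpha$. Thus $\mathcal QW_4=B_3$.

Now $W=W_1+W_2+W_3+W_4$ solves \eqref{goal}. The last three terms are tame, so $W$ has degree at most $N$ in each variable once $\frac34N+C\le N$.
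\end{proof}

\section{Proof of the Main Theorem}\label{mainproof}
We take $m$, $h$ and $K$ from Theorem \ref{profile}, and fix $\lambda=e^{-2\pi}$. At small scales (TWM) is a perturbation of \eqref{model}. We show that $K$ has only finitely many unstable directions, and adjust the data to avoid them. This is a discrete form of the usual stability analysis in similarity variables (compare \cite{Donninger}), but we do not need to locate any eigenvalues.

\subsection{Set up of the Iteration}
The spatial rotations of $dp_2\wedge dp_3$ span all constant $2$-forms. So after a rotation we can assume that $c_1=(dp_2\wedge dp_3)(X,Y)\ne0$. In normal coordinates at $o$, (TWM) has the form
\[
\square u=\sum_{i,l}F_{il}(u)(\partial_iu,\partial_lu),
\]
with smooth bilinear maps $F_{il}(u)$. The Christoffel symbols contribute only to the terms with $i+l=4$. There is no term with $i=l=3$, and the terms with $i+l=5$ add up to $c_1\Theta(\partial_2u,\partial_3u)$. Substituting $u=\eta\,w\circ\delta_{1/\eta}$ gives
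\begin{equation}\label{eta}
\square w=\sum_{i+l\le5}\eta^{5-i-l}F_{il}(\eta w)(\partial_iw,\partial_lw).
\end{equation}
This is smooth in $\eta$ near $0$. At $\eta=0$ it reads $\square w=c_1\Theta_o(\partial_2w,\partial_3w)$. Since $\Theta$ contains $h$, a nonzero multiple of $K$ solves this limit equation, and we rename it $K$. If $w$ solves \eqref{eta}, then $\lambda^{-1}w\circ\delta_\lambda$ solves it with $\eta$ replaced by $\lambda\eta$.

Let $\mathcal C=\{-1\le t\le-(x^2+y^2)^{1/2}\}$, and let $D$ be its base. The map $\delta_\lambda$ preserves the backward light cone and takes $\mathcal C$ into itself. The set $\delta_\lambda D$ is a spacelike plane section of the cone, and it lies in
\[
\mathcal C'=\mathcal C\cap\{t\le-\lambda^3\}.
\]
Let $\Omega\subset\mathcal C'$ be the closed region between $D$ and $\delta_\lambda D$. The sets $\delta_\lambda^n\Omega$, $n\geq 0$, cover $\mathcal C\setminus0$.

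Let $\mathcal X=H^{k+1}(D)\times H^k(D)$, with $k\ge3$ to be chosen, and with the norm
\[
\|(v_0,v_1)\|_k=\|v_0\|_{L^2}+\max_{|\mu|\le k}\|\nabla^\mu(\nabla v_0,v_1)\|_{L^2}.
\]
For $(\eta,f)$ near zero in $\R\times\mathcal X$, equation \eqref{eta} has a solution $w$ on $\mathcal C'$ such that $w-K$ has Cauchy data $f$ on $D$. Define
\[
\Psi(\eta,f)=\mbox{the Cauchy data on $D$ of }\ \lambda^{-1}w\circ\delta_\lambda-K .
\]
Then $\Psi$ is a smooth map into $\mathcal X$, and $\Psi(0,0)=0$ by self-similarity. Let $\mathcal L$ be its derivative in $f$ at $(0,0)$.

\subsection{The Estimate Needed}
\begin{lem}\label{spectrum}
If $k$ is large, the spectrum of $\mathcal L$ in $|z|>\frac12$ consists of isolated eigenvalues of finite multiplicity.
\end{lem}
\begin{proof}
$\mathcal Lf$ is the Cauchy data of $\lambda^{-1}v\circ\delta_\lambda$, where $v$ has data $f$ and solves the linearized equation $\square v=\sum b_j\partial_jv$. The coefficients $b_j$ are smooth on $\mathcal C'$. We claim that
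\begin{equation}\label{LY}
\|\mathcal Lf\|_k\le C_0(2\lambda)^k\|f\|_k+C_k\|f\|_{k-1},
\end{equation}
with $C_0$ independent of $k$.

By the energy estimates, the derivatives of $v$ of order at most $k$ are bounded by $C_k\|f\|_{k-1}$ in $L^2$ of $D$, of $\delta_\lambda D$ and of $\Omega$. So we only consider $|\mu|=k$. We have $\nabla^\mu(v\circ\delta_\lambda)=(Zv)\circ\delta_\lambda$, where $Z$ is a product of $k$ vector fields, each equal to
\[
\lambda^2\partial_y\qquad\mbox{or}\qquad\tfrac12(\lambda+\lambda^3)\partial_x-\tfrac12(\lambda-\lambda^3)\partial_t .
\]
The function $Zv$ solves the linearized equation with a source involving at most $k$ derivatives of $v$. The basic energy estimate therefore gives
\[
\|\partial Zv\|_{L^2(\delta_\lambda D)}\le C\|\partial Zv\|_{L^2(D)}+C_k\|f\|_{k-1},
\]
with $C$ independent of $k$. Expand $Z$ into monomials in $\partial_t,\partial_x,\partial_y$. The absolute values of the coefficients add up to at most $\lambda^k$. On $D$, use the equation to replace $\partial_t^2$ by $\partial_x^2+\partial_y^2$, modulo terms of lower order. Each monomial in $\partial Zv$ yields at most $2^k$ terms, each bounded by $\|f\|_k$. This proves \eqref{LY}.

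Fix $k$ with $C_0(2\lambda)^k\le\frac12$. For $|z|>\frac12$ we get
\[
(|z|-\tfrac12)\|f\|_k\le\|(z-\mathcal L)f\|_k+C_k\|f\|_{k-1}.
\]
By Rellich's theorem $z-\mathcal L$ is semi-Fredholm. It is invertible for large $z$, so its index is zero throughout $|z|>\frac12$, and the analytic Fredholm theorem applies.
\end{proof}

\subsection{A Singular Solution in the Cone}
\begin{prop}\label{cone}
For some $t_0>0$, (TWM) has a smooth solution on $\mathcal C\cap\{-t_0\le t<0\}$ such that
\begin{equation}\label{bounds}
|\partial^\mu u|\lesssim\rho^{1-\langle\mu\rangle}\quad\mbox{for }|\mu|\le2,\qand|\partial_3u|\gtrsim\rho^{-2}.
\end{equation}
\end{prop}
\begin{proof}
Choose $r\in(\frac12,1)$ so that $\mathcal L$ has no spectrum on $|z|=r$. Split $\mathcal X=\mathcal X_s\oplus\mathcal X_u$ according to the spectrum inside and outside this circle. By Lemma \ref{spectrum}, $\mathcal X_u$ has finite dimension. Smooth data are dense in $\mathcal X$, so $\mathcal X_s$ has a complement $\mathcal F$ consisting of smooth data.

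Let $\mathcal Y$ be the space of sequences $(f_n)_{n\ge0}$ in $\mathcal X$ with finite norm $\sup_nr^{-n}\|f_n\|_k$. Let $\mathcal Y_0$ be the subspace where $f_0\in\mathcal F$. The operator
\[
(f_n)\mapsto(f_{n+1}-\mathcal Lf_n)
\]
maps $\mathcal Y$ onto $\mathcal Y$: solve forward from $n=0$ in $\mathcal X_s$, and backward from $n=\infty$ in $\mathcal X_u$. Its kernel consists of the sequences $(\mathcal L^nf)$ with $f\in\mathcal X_s$. Hence it is an isomorphism from $\mathcal Y_0$ to $\mathcal Y$. Since $\lambda<r<1$ and $\Psi(0,0)=0$, the map
\[
\big(\eta,(f_n)\big)\mapsto\big(f_{n+1}-\Psi(\lambda^n\eta,f_n)\big)
\]
is $C^1$ from a neighborhood of zero in $\R\times\mathcal Y_0$ to $\mathcal Y$. By the implicit function theorem, for each small $\eta>0$ there is a sequence with
\[
f_{n+1}=\Psi(\lambda^n\eta,f_n),\qquad\|f_n\|_k\lesssim\eta r^n,\qquad f_0\mbox{ smooth}.
\]

Let $w_n$ be the solution corresponding to $(\lambda^n\eta,f_n)$. It is smooth, by induction and persistence of regularity, and $\|w_n-K\|_{C^2(\Omega)}\lesssim\eta r^n$. The functions $\lambda^nw_n\circ\delta_\lambda^{-n}$ on $\delta_\lambda^n\Omega$ all solve \eqref{eta} with parameter $\eta$, and their Cauchy data agree on the common boundaries. So they define one smooth solution $w$ on $\mathcal C\setminus0$. On $\delta_\lambda^n\Omega$ we have $\rho\sim\lambda^n$, and $\partial_3K$ has no zeros on $\Omega$. Therefore $w$ satisfies \eqref{bounds} if $\eta$ is small. Fix such an $\eta$, and take $u=\eta\,w\circ\delta_{1/\eta}$ and $t_0=\eta^3$.
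\end{proof}

\subsection{Size of the Initial Data}
For $0<\tau\le t_0$, the function $U(t,x,y)=u(\tau t,\tau x,\tau y)$ solves (TWM) on $\mathcal C\setminus0$. We estimate its data on $D$. At the point $(-\tau,\tau x,\tau y)$ we have $p_1=-\tau(1+x)$ and $p_3=-\frac\tau2(1-x)$. Hence
\[
\tau d\lesssim\rho^3\lesssim\tau,\qquad\mbox{where}\quad d=\tau^2+1-x .
\]
By \eqref{bounds}, on $D$ and uniformly in $\tau$,
\begin{equation}\label{U}
|U|\lesssim\tau^{\frac13},\qquad|\partial U|\lesssim\tau^{\frac13}d^{-\frac23},\qquad|\partial^2U|\lesssim\tau^{\frac13}d^{-\frac53}.
\end{equation}
Decompose $\partial U$ by a smooth dyadic partition of unity in $d$. The piece where $d\sim a$, with $\tau^2\lesssim a\lesssim1$, is supported in a cap of the disk of area $O(a^{3/2})$. It is therefore $O(\tau^{1/3}a^{1/12})$ in $L^2(D)$ and $O(\tau^{1/3}a^{1/12-1})$ in $H^1(D)$. Interpolating and summing over $a$ gives
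\begin{equation}\label{final}
\|\partial U\|_{L^2(D)}\lesssim\tau^{\frac13},\qquad
\|U\|_{L^2(D)}+\|\partial U\|_{H^\sigma(D)}\lesssim\tau^{\frac12-2\sigma}\quad\mbox{for }\tfrac1{12}<\sigma<\tfrac14 .
\end{equation}

\smallskip\noindent\textit{\textbf{(Blow Up without Concentration)}}
By \eqref{bounds}, $u$ tends to $o$ at the tip. The energy is scale invariant, so the first estimate in \eqref{final} is the energy bound we need. By \eqref{U}, $|\partial u|\lesssim\tau^{-2}$ at $t=-\tau$. At the point $(-\tau,\tau,0)$ we have $\rho=2\tau$, so \eqref{bounds} gives the matching lower bound.

\smallskip\noindent\textit{\textbf{(Blow Up from Small Data)}}
We may assume $s=1+\sigma$ with $\frac1{12}<\sigma<\frac14$. Extend the data of $U$ from $D$ to $\R^2$ by an extension operator bounded on all Sobolev spaces of nonnegative order, and multiply by a fixed cutoff equal to $1$ on $D$. By \eqref{final} we get smooth compactly supported data of size $O(\tau^{1/2-2\sigma})$ in $H^s\times H^{s-1}$. Since $s>1$, for small $\tau$ they take values in the coordinate chart, and their energy tends to zero with $\tau$.

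A smooth solution on $[-1,0]\times\R^2$ with these data would agree with $U$ on $\mathcal C\setminus0$, by uniqueness in cones. This is impossible because $\partial U$ is unbounded. Finally, a translation and an ordinary dilation turn $[-1,0]$ into $[0,\epsilon]$. They multiply the norm of the data by at most a constant depending on $\epsilon$, and we take $\tau$ small enough.\qed

\end{document}
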